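\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\usepackage[left=1.2in,top=1in,right=1.2in,bottom=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Prob}{\mathcal{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The empirical transport cost of log-concave measures]{On the exact order of the empirical transport cost for log-concave measures}
\author{Claude}
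\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu_N$ be the empirical measure of $N$ independent samples from a probability measure $\mu$ on $\R^d$, and let $p>1$. For every log-concave $\mu$ we determine the expected optimal transport cost of order $p$ between $\mu$ and $\mu_N$, up to factors that depend on $p$ alone. The answer is an explicit integral of the masses of Euclidean balls, valid for all sample sizes and in all dimensions. The same integral is a lower bound for every probability measure. The two-sided estimate for log-concave measures extends to $p=1$ with constants depending on $d$.

The lower bound comes from a random test function built on all scales at once. For the upper bound we spread each sample over a growing chain of balls, and we control the resulting flux by two maximal inequalities whose constants do not depend on the dimension.
\end{abstract}

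\maketitle

\section{Introduction}\label{sec:intro}

Fix $d\ge1$ and let $\Prob(\R^d)$ be the set of Borel probability measures on $\R^d$. Given $\mu\in\Prob(\R^d)$, draw independent points $X_1,X_2,\dots$ with law $\mu$ and put $\mu_N:=\frac1N\sum_{i=1}^N\delta_{X_i}$. For $p\ge1$ we are interested in the size of $\T_p(\mu,\mu_N)$, where
\[
\T_p(\mu,\nu):=\inf_{\pi}\int_{\R^d\times\R^d}|x-y|^p\,d\pi(x,y)
\]
and $\pi$ runs over the couplings of $\mu$ and $\nu$. The Wasserstein distance is $\W_p:=\T_p^{1/p}$.

The standard answer is due to Fournier and Guillin \cite{FG}. If $\mu$ has enough moments, then
\begin{equation}\label{eq:FG}
\E[\T_p(\mu,\mu_N)]\le C\begin{dcases}N^{-1/2}&\text{if }p>d/2,\\ N^{-1/2}\log(N+1)&\text{if }p=d/2,\\ N^{-p/d}&\text{if }p<d/2.\end{dcases}
\end{equation}
Larsson, Park and Wiesel \cite{LPW} sharpened the accompanying deviation inequalities and extended them to general radial costs. Bounds of this kind describe the worst law in a moment class, and for a given $\mu$ they can be far from the truth. For instance, the simulations in \cite[Section 4]{LPW} show a decay faster than $N^{-1/2}$ for Gaussian and Weibull samples when $p=2,3$.

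The true rates, where they are known, vary a great deal. For $p=2$ one finds $1/N$ for the uniform law on an interval, $\log\log N/N$ for the Gaussian on the line, $\log N/N$ for the uniform law on a square, $(\log N)^2/N$ for the Gaussian in the plane, and $N^{-2/d}$ for both laws when $d\ge3$. All these measures are log-concave, and the rates were obtained by arguments adapted to each case.

Our purpose is to give one formula for the whole class. Let $V(x,r)$ be the $\mu$-mass of the ball with center $x$ and radius $r$. Let $R(x)$ be the radius at which this mass reaches $1/2$, and define
\begin{equation}\label{eq:H}
H_N(x):=\left(\int_0^{R(x)}\frac{r\,dr}{1+NV(x,r)}\right)^{1/2}.
\end{equation}
We prove that for every $p>1$, every log-concave $\mu$ and every $N$,
\begin{equation}\label{eq:main}
c_p\int H_N^p\,d\mu\le\E[\T_p(\mu,\mu_N)]\le C_p\int H_N^p\,d\mu .
\end{equation}

We see three contributions. The first is \eqref{eq:main} itself. A two-sided estimate for all log-concave measures was known on the line \cite{BL}, where the optimal coupling is explicit. We know of none for $d\ge2$, even with constants depending on $d$. Ours depend on $p$ only, so the estimate also holds in Hilbert space.

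Second, the left inequality in \eqref{eq:main} holds for \emph{every} probability measure. It shows that the logarithm of Ajtai, Koml\'os and Tusn\'ady \cite{AKT} is forced by the growth of ball masses alone, with no need for a density or for a planar structure.

Third, the formula is easy to evaluate. For $1\le p<2$ it implies that the rate of a log-concave law depends only on the eigenvalues $\sigma_1^2\ge\dots\ge\sigma_d^2$ of its covariance matrix. Up to factors depending on $d$ and $p$, the mean of $\W_p(\mu,\mu_N)$ is
\begin{equation}\label{eq:rho}
\rho_N:=\frac{\sigma_1}{\sqrt N}+\sqrt{\frac{\sigma_1\sigma_2\log N}{N}}+\max_{1\le k\le d}\Big(\frac{\sigma_1\cdots\sigma_k}{N}\Big)^{1/k},
\end{equation}
with $\sigma_2:=0$ if $d=1$.

\subsection{Related work}
We review three strands of the literature.

\subsubsection*{General bounds}
Upper bounds under moment or covering assumptions go back to Dudley \cite{Du}. They were developed in \cite{DSS,BLG,FG,WB,Lei,Fo,LPW}, and recently in \cite{DFM}. Lower bounds for general measures usually come from quantization \cite{Du,WB}. They see a single scale and miss the planar logarithm.

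\subsubsection*{Exact rates}
The uniform law on the cube is treated in \cite{AKT,TalBook}, and limiting constants are studied in \cite{AST,GT,AGGT}. The two works closest to ours are \cite{BL} and \cite{CGPT}. Bobkov and Ledoux \cite[Section 6]{BL} give two-sided bounds for log-concave laws on $\R$ in terms of the quantile function. Caglioti, Goldman, Pieroni and Trevisan \cite{CGPT} find the asymptotic rate for all $p$ and $d$ for a class of radially symmetric laws with rapid decay, and the prefactor when $p\le d$. Their class contains the Gaussian, which had been studied in \cite{Le,LZ,Tal18}.

\subsubsection*{Origin of the tools}
The linearization of the transport cost by a negative Sobolev norm, and the use of a regularized Green function as test function, come from \cite{CLPS,AST}; see also \cite{Pe,Le}. Combining this norm with Rosenthal's inequality, and letting the smoothing depend on the position, are ideas of Ledoux \cite{Le}. Lemma~\ref{lem:twopoint} is an inequality of Haj\l asz type \cite{Ha}. Maximal functions with a dilated ball in the denominator appear in \cite{NTV}. What we add is a way of working with balls alone, in which the log-concavity of $V(x,\cdot)$ takes the place of the doubling property.

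\subsection{Organization of the paper}
Section~\ref{sec:main} states the main result, Theorem~\ref{thm:main}. Section~\ref{sec:examples} evaluates the formula in several cases and compares it with earlier estimates. The proof occupies Section~\ref{sec:proof}.

\subsection{Notation}
We write $B(x,r)$ for the open Euclidean ball, and set
\[
V(x,r):=\mu(B(x,r)),\qquad R(x):=\sup\{r\ge0: V(x,r)<1/2\},\qquad \phi(x,r):=\frac{\ind{V(x,r)<1/2}}{1+NV(x,r)}.
\]
Thus $H:=H_N$ satisfies $H(x)^2=\int_0^\infty r\phi(x,r)\,dr$. The function $R$ is finite and $1$-Lipschitz, and
\begin{equation}\label{eq:HR}
R(x)^2/(N+2)\le H(x)^2\le R(x)^2 .
\end{equation}
The norm of $L^s(\mu)$ is $\|\cdot\|_s$, and $q:=p/(p-1)$. We write $a\asymp b$ if $cb\le a\le Cb$. The positive constants $c,C$ may change from line to line, and each section says what they depend on.

\section{Main result}\label{sec:main}

A measure $\mu\in\Prob(\R^d)$ is \emph{log-concave} if
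\[
\mu((1-t)A+tB)\ge\mu(A)^{1-t}\mu(B)^t
\]
for all compact sets $A,B$ and all $t\in(0,1)$. By a theorem of Borell \cite{Bo}, this means that $\mu$ has a log-concave density on the affine hull of its support. Gaussian measures and uniform measures on convex bodies are examples, as are products and linear images of log-concave measures.

\begin{thm}\label{thm:main}
Let $p\in(1,\infty)$. There are constants $c_p,C_p>0$, depending only on $p$, such that the following holds for all $d\ge1$ and $N\ge1$.
\begin{enumerate}[label=(\alph*)]
\item For every $\mu\in\Prob(\R^d)$,
\[
\E[\T_p(\mu,\mu_N)]\ge c_p\int H_N^p\,d\mu .
\]
\item For every log-concave $\mu\in\Prob(\R^d)$,
\[
\E[\T_p(\mu,\mu_N)]\le C_p\int H_N^p\,d\mu .
\]
\end{enumerate}
\end{thm}

One can read $H_N(x)$ as the distance traveled by the mass near $x$. The radii with $NV(x,r)\le1$ contribute to \eqref{eq:H} the squared distance from $x$ to the sample. A larger ball holds a relative excess of sample points of order $(NV(x,r))^{-1/2}$. Clearing this excess displaces the mass in the ball by about $r(NV(x,r))^{-1/2}$, and the displacements due to different scales add in squares.

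Our constants degenerate as $p\downarrow1$. If they may depend on the dimension, the endpoint is covered as well.

\begin{cor}\label{cor:cov}
Let $1\le p<2$, let $\mu\in\Prob(\R^d)$ be log-concave, and let $\rho_N$ be as in \eqref{eq:rho}. Then for all $N\ge1$,
\[
\E[\W_p(\mu,\mu_N)]\asymp\E[\T_p(\mu,\mu_N)]^{1/p}\asymp\|H_N\|_p\asymp\rho_N,
\]
with constants depending only on $d$ and $p$.
\end{cor}

We do not know whether \eqref{eq:main} holds for $p=1$ with constants independent of $d$. Some assumption on $\mu$ is needed in Theorem~\ref{thm:main}(b): for the uniform law on three points, the two sides have orders $N^{-1/2}$ and $N^{-p/2}$.

\begin{rmk}
Theorem~\ref{thm:main} holds on a separable Hilbert space. We may assume that $\mu$ has a finite $p$th moment, since otherwise the cost is infinite and $\mu$ is not log-concave. Apply the theorem to the images of $\mu$ under finite rank orthogonal projections $P_n$ increasing to the identity. The transport costs increase to $\T_p(\mu,\mu_N)$. The masses of the closed balls around $P_nx$ decrease to those around $x$, so the functions \eqref{eq:H}, evaluated at $P_nx$, increase to $H_N(x)$.
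\end{rmk}

\begin{rmk}
The map $(X_1,\dots,X_N)\mapsto\W_p(\mu,\mu_N)$ is Lipschitz with constant $N^{-1/\max(p,2)}$. Let $\mu$ be log-concave with Poincar\'e constant $\kappa^2$. Since the Poincar\'e inequality tensorizes and implies exponential concentration, Theorem~\ref{thm:main}(b) gives
\[
\PP\big(\W_p(\mu,\mu_N)>C_p^{1/p}\|H_N\|_p+t\big)\le C\exp\big(-cN^{1/\max(p,2)}t/\kappa\big),\qquad t>0,
\]
with universal constants $c,C$.
\end{rmk}

\section{Examples}\label{sec:examples}

In this section constants depend on $d$ and $p$, unless we say otherwise. We first bound $H_N$ in terms of the covariance. For a log-concave $\mu$ with $\sigma_d>0$, put
\[
v(r):=\prod_{i=1}^d\min(1,r/\sigma_i),\qquad \bar H^2:=\int_0^{\sigma_1}\frac{r\,dr}{1+Nv(r)} .
\]

\begin{prop}\label{prop:cov}
Let $\mu\in\Prob(\R^d)$ be log-concave with $\sigma_d>0$.
\begin{enumerate}[label=(\alph*)]
\item For all $x$ and $r$ we have $V(x,r)\le Cv(r)$ and $H_N(x)\ge c\bar H$.
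\item If $1\le p<2$, then $\|H_N\|_p\le C\bar H$.
\item If $d\ge3$ and $1\le p<d$, then $\|H_N\|_p\le C\sigma_1N^{-1/d}$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose coordinates in which $\mu$ is centered and has diagonal covariance. Put $z_i:=x_i/\sigma_i$ and $\omega(x):=1+|z|$. In the variable $z$, the density of $\mu$ is at most $Ce^{-c|z|}$ everywhere and at least $c$ on $[-c,c]^d$; see \cite[Section 5]{LV}. Hence $V(x,r)\le Cv(r)$ and $c\sigma_1\le R(x)\le C\sigma_1\omega(x)$. This proves (a), and shows that
\begin{equation}\label{eq:Hsplit}
H(x)^2\le\int_0^{\sigma_1}r\phi(x,r)\,dr+C\sigma_1^2\,\omega(x)^2\phi(x,\sigma_1).
\end{equation}

For $r\le\sigma_1$, tile $\R^d$ by boxes $Q$ with sides $\min(r,\sigma_i)/(2\sqrt d)$. Then $V(x,r)\ge\mu(Q)$ for $x\in Q$. In the variable $z$, each box has diameter at most $1$ and volume comparable to $v(r)$. Summing over the boxes gives, for $\beta\in(0,1)$,
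\begin{equation}\label{eq:boxes}
\int\frac{\omega(x)^{-d-1}}{V(x,r)}\,d\mu(x)\le\frac{C}{v(r)},\qquad \int\frac{\omega(x)^{p}}{V(x,r)^{\beta}}\,d\mu(x)\le\frac{C_\beta}{v(r)^{\beta}} .
\end{equation}
The first bound and \eqref{eq:Hsplit} yield $\int H^2\omega^{-d-3}\,d\mu\le C\bar H^2$. All moments of $\omega$ are bounded, so H\"older's inequality gives (b).

For (c), choose $\beta$ with $p/d<\beta<\min(1,p/2)$, so that $\phi^{p/2}\le(NV)^{-\beta}$. Split the integral in \eqref{eq:Hsplit} at the radii $2^j\sigma_1N^{-1/d}$, $j\ge0$. Minkowski's inequality, the second bound in \eqref{eq:boxes} and $v(r)\ge(r/\sigma_1)^d$ give
\[
\|H\|_p\le C\sigma_1N^{-1/d}\sum_{j\ge0}2^{j(1-d\beta/p)}+C\sigma_1N^{-\beta/p}\le C\sigma_1N^{-1/d}.\qedhere
\]
\end{proof}

\subsection{Estimates for general log-concave measures}
The last term of \eqref{eq:rho} is at least $\sigma_dN^{-1/d}$. Theorem~\ref{thm:main}, Corollary~\ref{cor:cov} and Proposition~\ref{prop:cov}(c) therefore give the following.

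\begin{ex}[The range $p<d$]\label{ex:sub}
Let $d\ge3$ and $1\le p<d$. Every log-concave $\mu\in\Prob(\R^d)$ satisfies
\[
c\,\sigma_d^p\,N^{-p/d}\le\E[\T_p(\mu,\mu_N)]\le C\sigma_1^p\,N^{-p/d}.
\]
\end{ex}

\subsection{Estimates for Gaussian measures}
Let $\mu$ be the standard Gaussian measure, with density $\varphi$. Put $\delta:=1/(1+|x|)$ and $n:=N\varphi(x)\delta^d$. For $r\le\delta$ we have $V(x,r)\asymp\varphi(x)r^d$. For $\delta\le r\le R(x)$ we have $V(x,r)\ge c\varphi(x)\delta^de^{cr/\delta}$. Indeed, this is clear for bounded $x$, and for large $x$ the ball $B(x,r)$ contains a ball of radius $\delta/2$ centered at distance $|x|-r/2$ from the origin. Hence
\[
H_N(x)^2\asymp\delta^2\int_0^1\frac{s\,ds}{1+ns^d}\quad\text{if }n\ge1,\qquad H_N(x)\le C\delta\log(e/n)\quad\text{if }n\le1 .
\]
Integration in polar coordinates gives all the Gaussian rates.

\begin{ex}[Standard Gaussian]\label{ex:gauss}
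For $p>1$ and $N\ge3$, the order of $\E[\T_p(\mu,\mu_N)]$ is as follows.
\[
\begin{array}{c|ccc}
&p<\max(d,2)&p=\max(d,2)&p>\max(d,2)\\ \hline
d=1&N^{-p/2}&N^{-1}\log\log N&N^{-1}(\log N)^{-p/2}\\
d=2&(N^{-1}\log N)^{p/2}&N^{-1}(\log N)^2&N^{-1}(\log N)^{1-p/2}\\
d\ge3&N^{-p/d}&N^{-1}(\log N)^{d/2}&N^{-1}(\log N)^{d-1-p/2}
\end{array}
\]
\end{ex}

\subsection{Estimates without convexity}
Theorem~\ref{thm:main}(a) turns any upper bound on ball masses into a lower bound on the cost.

\begin{ex}[Measures of dimension at least two]\label{ex:frostman}
Suppose that $\mu\in\Prob(\R^d)$ satisfies $V(x,r)\le(r/L)^2$ for all $x$ and $r$. Then $R\ge L/\sqrt2$, and for every $p>1$,
\[
\E[\T_p(\mu,\mu_N)]\ge c_p\,L^p\Big(\frac{\log(1+N/2)}{2N}\Big)^{p/2},
\]
where $c_p$ is the constant of Theorem~\ref{thm:main}.
\end{ex}

\subsection{Comparison}
We relate these examples to earlier estimates.
\begin{enumerate}
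\item In \eqref{eq:FG} the rate $N^{-p/d}$ stops at $p=d/2$. By Example~\ref{ex:sub} it persists for all log-concave laws up to $p=d$ when $d\ge3$. By Example~\ref{ex:gauss} this threshold is optimal.
\item For the uniform law on the cube, $V(x,r)\asymp r^d$ when $r\le R(x)\asymp1$. Thus $H_N$ has order $N^{-1/2}$, $\sqrt{\log(N+1)/N}$ or $N^{-1/d}$, according as $d=1$, $d=2$ or $d\ge3$. These are the classical matching rates \cite{AKT,TalBook}.
\item The rates in Example~\ref{ex:gauss} are known \cite{BL,Le,LZ,Tal18,CGPT}, and we list them as a check on the formula. Unlike \cite{CGPT}, we do not obtain limiting constants. On the other hand, we need no symmetry, and our bounds are uniform in $\mu$, $N$ and $d$.
\end{enumerate}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Subsection~\ref{sec:scales} collects elementary facts about $H$, and Subsection~\ref{sec:sketch} outlines the argument. The two parts of the theorem are proved in Subsections~\ref{sec:lower} and~\ref{sec:upper}, where \emph{all constants depend on $p$ only}. Corollary~\ref{cor:cov} is deduced in Subsection~\ref{sec:cor}. We use the symmetrization, L\'evy, Khintchine--Kahane and Sudakov--Fernique inequalities as found in \cite{LT}.

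\subsection{Scales}\label{sec:scales}
For $r>0$ define
\[
g(x,r):=r^2\phi(x,r),\qquad A(x,r):=\int_r^\infty s\phi(x,s)\,ds,\qquad h(x,r)^2:=\tfrac12g(x,r)+A(x,r).
\]
The function $\phi$ decreases when the ball is enlarged. Hence $h(x,r)\le H(x)$, and for $L\ge1$,
\begin{equation}\label{eq:shift}
0\le A(x,r)-A(x,Lr)\le L^2g(x,r),\qquad\text{so that}\qquad g(x,r)+A(x,Lr)\asymp_L h(x,r)^2 .
\end{equation}
If $|x-y|\le r\le s$, then $B(x,s)\subset B(y,2s)$. Therefore
\begin{equation}\label{eq:move}
g(y,2r)\le4g(x,r)\quad\text{and}\quad A(y,2r)\le4A(x,r)\qquad\text{whenever }|x-y|\le r.
\end{equation}
We often use that $t\mapsto t(t+A)^{\beta-1}$ is nondecreasing for $\beta>0$ and $A\ge0$. An expression $gh^{\alpha}$ is read as $0$ when $g=0$.

\begin{lem}\label{lem:sum}
Let $\beta>0$, $\lambda>1$ and $r_k=r_0\lambda^k$. Then, with constants depending only on $\beta$ and $\lambda$,
\[
\sum_{k\in\Z}g(x,r_k)\,h(x,r_k)^{2\beta-2}\asymp H(x)^{2\beta}.
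\]
\end{lem}

\begin{proof}
Write $g_k,A_k,h_k$ for the values at $(x,r_k)$, and put $\Delta_k:=A_k-A_{k+1}$. Monotonicity of $\phi$ gives $cg_{k+1}\le\Delta_k\le Cg_k$. For any numbers $a>b\ge0$ we have $a^\beta-b^\beta\asymp(a-b)a^{\beta-1}$. Hence
\begin{align*}
A_k^\beta-A_{k+1}^\beta&\le C\Delta_k(\Delta_k+A_k)^{\beta-1}\le Cg_kh_k^{2\beta-2},\\
g_kh_k^{2\beta-2}&\le C\Delta_{k-1}(\Delta_{k-1}+A_k)^{\beta-1}\le C(A_{k-1}^\beta-A_k^\beta).
\end{align*}
Sum over $k$. The sums telescope, since $A_k\to H(x)^2$ as $k\to-\infty$ and $A_k=0$ for large $k$.
\end{proof}

\subsection{Sketch of the proof}\label{sec:sketch}
Take $p=2$ for simplicity. For the lower bound, we place around each sample $y$ a bump of radius $r$ and height about $g(y,r)$, for every dyadic $r$. Let $f$ be the centered sum of all the bumps. Each sample sits on top of its own bumps, so the mean of $\int f\,d(\mu_N-\mu)$ is about $\int H^2d\mu$. On the other hand, the slopes of the bumps at a point $x$ add in squares, and so $f$ has slope about $H(x)$ there. A transport can change the integral of $f$ by at most slope times displacement. The displacement must therefore be of order $H$.

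For the upper bound, we replace each sample $y$ by the restriction of $\mu$ to a ball of radius at most $CH(y)$ and mass at least $1/N$. We pass from this ball to $\mu$ through a chain of concentric balls. By the Poincar\'e inequality, the step at radius $r$ is carried by a flux of size $r/V(y,r)$. It remains to bound the variance of the total flux. The difficulty is that $V(y,\cdot)$ is far from doubling, both in the tails of $\mu$ and in high dimension. We deal with this by taking consecutive radii very close to each other. Log-concavity then lets us absorb the resulting ratios of masses by passing to $V(y,\theta r)$ for a small constant $\theta$, and this changes $H$ only by a constant factor.

\subsection{Proof of Theorem \ref{thm:main}(a)}\label{sec:lower}
We may assume that $\mu$ has a finite $p$th moment, since otherwise the cost is infinite. Then $\|H\|_p<\infty$ by \eqref{eq:HR}.

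Put $r_k:=2^k$ and fix a finite set $I\subset\Z$. In this subsection $k$ ranges over $I$. For a family $\mathbf f=(f_k)$ of $C^2$ functions and a point $x$, define the seminorm
\[
[\mathbf f]_x:=\max_{j\in\Z}\Big|\sum_{k\ge j}\nabla f_k(x)\Big|+\max_k\frac{|f_k(x)|}{r_k}+\max_k\,r_k\sup_{|z-x|\le r_k}\|D^2f_k(z)\|_{\rm op}.
\]

\begin{lem}\label{lem:twopoint}
The function $f=\sum_kf_k$ satisfies $|f(x)-f(y)|\le2|x-y|\,([\mathbf f]_x+[\mathbf f]_y)$ for all $x,y$.
\end{lem}

\begin{proof}
Let $r_{j-1}<|x-y|\le r_j$. By Taylor's formula at $x$, the terms with $k\ge j$ contribute at most
\[
|x-y|\Big|\sum_{k\ge j}\nabla f_k(x)\Big|+\frac{|x-y|^2}2\sum_{k\ge j}\frac{[\mathbf f]_x}{r_k}\le2|x-y|\,[\mathbf f]_x ,
\]
and in fact at most $|x-y|$ times the sum of the first and third terms of $[\mathbf f]_x$. The terms with $k<j$ contribute at most $\sum_{k<j}(|f_k(x)|+|f_k(y)|)$. Since $\sum_{k<j}r_k\le2|x-y|$, this is at most $2|x-y|$ times the sum of the second terms of $[\mathbf f]_x$ and $[\mathbf f]_y$.
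\end{proof}

Fix a smooth nonincreasing function $\psi$ with $\psi=1$ on $(-\infty,1/4]$ and $\psi=0$ on $[1,\infty)$. Set
\[
\psi_k(z):=\psi(|z|^2/r_k^2),\qquad a_k(y):=g(y,4r_k)\,h(y,4r_k)^{p-2},\qquad\Phi(y):=\big(a_k(y)\psi_k(\cdot-y)\big)_{k}.
\]
We have $a_k\le Cr_k^p$ if $p\le2$ and $a_k\le Cr_k^2R^{p-2}$ if $p\ge2$. So $a_k$ is locally bounded and $\mu$-integrable.

\begin{lem}\label{lem:slope}
For all $x,y\in\R^d$ and $m\le N$,
\[
[\Phi(y)]_x\le CH(x)^{p-1}\qquad\text{and}\qquad\E\Big[\Big[\sum_{i=1}^m\big(\Phi(X_i)-\E\Phi(X_i)\big)\Big]_x^q\Big]\le CH(x)^p .
\]
\end{lem}

\begin{proof}
Fix $x$. The $k$th component of $\Phi(y)$ affects $[\,\cdot\,]_x$ only if $y\in B_k:=B(x,2r_k)$. Put $b_k:=\sup_{y\in B_k}a_k(y)/r_k$.

\textbf{Step 1:} We show that
\begin{equation}\label{eq:bk}
\sum_kb_k^2\,\big(1+N\mu(B_k)\big)\le CH(x)^{2p-2}.
\end{equation}
Let $y\in B_k$. By \eqref{eq:move} we have $g(y,4r_k)\le4g(x,2r_k)$ and
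\[
\tfrac14A(x,8r_k)\le A(y,4r_k)\le4A(x,2r_k).
\]
Use the upper bound on $A$ if $p\ge2$, and the lower bound together with \eqref{eq:shift} if $p<2$. In both cases $a_k(y)\le Cg(x,2r_k)h(x,2r_k)^{p-2}$. Since $g(x,2r_k)(1+N\mu(B_k))\le4r_k^2$, the $k$th term in \eqref{eq:bk} is at most $Cg(x,2r_k)h(x,2r_k)^{2p-4}$. Now apply Lemma~\ref{lem:sum} with $\beta=p-1$.

The gradient $\nabla\psi_k(x-y)$ vanishes unless $r_k/2<|x-y|<r_k$, and this holds for at most one $k$. Hence $[\Phi(y)]_x\le C\max_kb_k$, and \eqref{eq:bk} gives the first claim.

\textbf{Step 2:} Fix points $y_1,\dots,y_m$, and let $n_k$ of them lie in $B_k$. Let $\gamma_i$ be independent standard Gaussian variables and $\mathbf f:=\sum_i\gamma_i\Phi(y_i)$. We show that
\begin{equation}\label{eq:gauss}
\E\big[[\mathbf f]_x^2\big]\le C\sum_kb_k^2n_k .
\end{equation}
The vectors $\nabla f_k(x)$ involve disjoint sets of the $\gamma_i$, so they are independent and symmetric. Their second moments are at most $Cb_k^2n_k$, and L\'evy's inequality handles the first term of $[\mathbf f]_x$. In the other two terms we bound the squared maximum over $k$ by the sum of the squares. Clearly $\E[f_k(x)^2]\le r_k^2b_k^2n_k$.

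For the third term, fix $k$. Write $z=x+r_k\xi$ with $|\xi|\le1$, and $y_i=x+r_k\eta_i$. Only the $n_k$ indices with $|\eta_i|<2$ matter. With $c_i:=a_k(y_i)/r_k\le b_k$, we have for a unit vector $u$
\[
r_k\,D^2f_k(z)[u,u]=\sum_i\gamma_ic_i\Big(4\psi''(|\xi-\eta_i|^2)\langle\xi-\eta_i,u\rangle^2+2\psi'(|\xi-\eta_i|^2)\Big).
\]
The bracket is bounded, and it is a Lipschitz function of the four numbers $\langle\xi,\eta_i\rangle$, $\langle u,\eta_i\rangle$, $|\xi|^2$ and $\langle\xi,u\rangle$, with universal constants. So this Gaussian process in $(\xi,u)$ has smaller increments than
\[
C\sum_ic_i\big(\gamma_i^1\langle\xi,\eta_i\rangle+\gamma_i^2\langle u,\eta_i\rangle+\gamma_i^3|\xi|^2+\gamma_i^4\langle\xi,u\rangle\big),
\]
where the $\gamma_i^j$ are independent standard Gaussian variables. The expected supremum of the latter process is at most $C(\sum_ic_i^2)^{1/2}$. By the Sudakov--Fernique inequality and symmetry, $r_k\sup_z\|D^2f_k(z)\|_{\rm op}$ has mean at most $Cb_k\sqrt{n_k}$. All moments of a Gaussian seminorm are comparable, so its second moment is at most $Cb_k^2n_k$. This proves \eqref{eq:gauss}.

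\textbf{Step 3:} Symmetrize, replace the random signs by Gaussian variables, and use \eqref{eq:gauss} together with the comparison of Gaussian moments. This bounds the expectation in the lemma by $C\E[(\sum_kb_k^2n_k)^{q/2}]$. Here $n_k$ is now binomial with mean at most $N\mu(B_k)$. For $s=\max(q/2,1)$ we have $\E[n_k^s]^{1/s}\le C(1+N\mu(B_k))$. Minkowski's inequality and \eqref{eq:bk} then give the bound $CH(x)^{(p-1)q}=CH(x)^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $\mathbf f:=\sum_{i=1}^N(\Phi(X_i)-\E\Phi(X_i))$ and $f:=\sum_kf_k$. For each fixed $x$ we have $\E[f(x)]=0$. Hence
\[
\E\int f\,d(\mu_N-\mu)=\E[f(X_1)]=\sum_k\int a_k(y)\Big(1-\int\psi_k(x-y)\,d\mu(x)\Big)d\mu(y)\ge\frac12\int\sum_ka_k\,d\mu ,
\]
because $a_k(y)\ne0$ forces $V(y,r_k)<1/2$.

On the other hand, integrate Lemma~\ref{lem:twopoint} against an optimal coupling and apply H\"older's inequality. This gives
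\[
\E\int f\,d(\mu_N-\mu)\le2\,\E[\T_p(\mu,\mu_N)]^{1/p}\bigg(\Big(\int\E\big[[\mathbf f]_x^q\big]\,d\mu(x)\Big)^{1/q}+\E\big[[\mathbf f]_{X_1}^q\big]^{1/q}\bigg).
\]
Both terms in the bracket are at most $C\|H\|_p^{p-1}$ by Lemma~\ref{lem:slope}. For the second one, condition on $X_1=x$, bound the summand $i=1$ by the first estimate of the lemma, and bound the sum of the others by the second. Thus
\[
\int\sum_{k\in I}a_k\,d\mu\le C\,\E[\T_p(\mu,\mu_N)]^{1/p}\,\|H\|_p^{p-1}.
\]
Let $I$ increase to $\Z$. By Lemma~\ref{lem:sum} with $\beta=p/2$, the limit of the left side is at least $c\|H\|_p^p$. Since $\|H\|_p<\infty$, the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(b)}\label{sec:upper}
The case of a Dirac mass is trivial. Otherwise we restrict to the affine hull of the support and assume that $\mu$ has a density. Then $V(y,\cdot)$ is continuous and $V(y,R(y))=1/2$. Centers $y$ of balls are taken in the support of $\mu$.

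We use three properties of log-concave measures. The first is immediate from the definition.
\begin{enumerate}[label=(L\arabic*)]
\item The function $r\mapsto\log V(y,r)$ is concave.
\item (Lov\'asz and Simonovits \cite[Theorem 2.8]{LS}.) For $t\ge1$ we have $1-V(y,tr)\le(1-V(y,r))^{(t+1)/2}$.
\item (Kannan, Lov\'asz and Simonovits \cite{KLS}; Bobkov \cite{Bob}.) There is a universal constant $C$ such that for every log-concave probability measure $\nu$ with a density, every point $y$ and every Lipschitz function $f$,
\[
\int\Big|f-\int f\,d\nu\Big|\,d\nu\le C\Big(\int|x-y|^2\,d\nu(x)\Big)^{1/2}\int|\nabla f|\,d\nu .
\]
\end{enumerate}
Taking $r=R(y)$ in (L2) gives
\begin{equation}\label{eq:borell}
\int|x-y|^s\,d\mu(x)\le C_sR(y)^s\qquad\text{for }s\ge1.
\end{equation}
We have $V\le-\log(1-V)\le\frac32V$ when $V\le1/2$. So (L2) also gives $V(y,s)\le3(s/r)V(y,r)$ for $s\le r\le R(y)$, and therefore
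\begin{equation}\label{eq:reverse}
V(y,s)\le6\,\frac sr\,V(y,r)\qquad\text{for }0<s\le r\le2R(y).
\end{equation}

We fix the parameters
\[
\ep:=\tfrac17\min(p-1,1),\qquad\lambda:=1+\ep,\qquad\theta:=\ep/2,
\]
and define two maximal functions:
\begin{align*}
\M_1u(y)&:=\sup_{r>0}\frac1{V(y,3r/2)}\int_{B(y,r)}|u|\,d\mu,\\
\M_2u(x)&:=\sup_{(y,r):\,|x-y|<\lambda r}\ \frac1{V(y,(1+3\ep)r)}\int_{B(y,\ep r)}|u|\,d\mu .
\end{align*}

\begin{lem}\label{lem:max}
For $1<s\le\infty$, the operators $\M_1$ and $\M_2$ are bounded on $L^s(\mu)$, with norms depending only on $s$.
\end{lem}

\begin{proof}
Both are contractions on $L^\infty(\mu)$. By Marcinkiewicz interpolation it suffices to show that $\mu(\M_iu>t)\le8\|u\|_1/t$.

For $\M_1$, monotone convergence allows us to restrict the supremum to a finite set of radii, and to consider only a bounded part $E$ of the level set. For each $y\in E$ fix a radius $r(y)$ at which the quotient exceeds $t$. Choose $y_1,y_2,\dots$ successively, taking $y_j\in E\setminus\bigcup_{i<j}B(y_i,3r_i/2)$ with $r_j:=r(y_j)$ maximal. The process stops, and then the balls $B(y_j,3r_j/2)$ cover $E$. Suppose that $x\in B(y_i,r_i)\cap B(y_j,r_j)$ with $i<j$. Then $r_j\le r_i$ and $|y_i-y_j|\ge3r_i/2$, so
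\[
\langle y_i-x,y_j-x\rangle<-\tfrac18r_i^2\le-\tfrac18|y_i-x|\,|y_j-x| .
\]
If $m\ge2$ unit vectors have pairwise inner products below $-1/8$, then the squared norm of their sum is less than $m-m(m-1)/8$. Hence $m\le8$. So no point lies in more than eight of the balls $B(y_j,r_j)$, and
\[
\mu(E)\le\sum_jV(y_j,3r_j/2)\le8\|u\|_1/t .
\]

For $\M_2$, a compact subset of the level set is covered by finitely many balls $B(y,\lambda r)$ for which the quotient exceeds $t$. Going through the radii in decreasing order, select a maximal disjoint family among the small balls $B(y,\ep r)$. If $B(y',\ep r')$ meets a selected ball $B(y,\ep r)$ with $r'\le r$, then $B(y',\lambda r')\subset B(y,(1+3\ep)r)$. So the compact set has measure at most $\|u\|_1/t$.
\end{proof}

We now construct the chain of balls. Put $r_k=r_k(y):=\lambda^{-k}R(y)$ for $k\ge0$. Let $n=n(y)$ be the largest $k\ge0$ with $NV(y,\theta r_k)\ge1$, and let $n=0$ if there is no such $k$. In either case $NV(y,\theta r_{n+1})<1$, and so
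\begin{equation}\label{eq:last}
r_{n}\le CH(y).
\end{equation}
For $1\le k\le n$ we have
\begin{equation}\label{eq:active}
\frac{r_k^2}{NV(y,\theta r_k)}\asymp g(y,\theta r_k).
\end{equation}
The flux of the sample $y$ at the point $x$ will be bounded in terms of
\[
J(y,x):=\sum_{k=1}^{n(y)}\frac{r_k}{V(y,r_k)}\,\ind{|x-y|<\lambda r_k}.
\]
The next lemma is the main estimate.

\begin{lem}\label{lem:flux}
We have
\[
\int\E\Big[\Big(\frac1{N^2}\sum_{i=1}^NJ(X_i,x)^2\Big)^{p/2}\Big]\,d\mu(x)\le C\|H\|_p^p .
\]
\end{lem}

\begin{proof}
Put $D(x):=\frac1N\int J(y,x)^2\,d\mu(y)$. When $y$ is fixed we write $V(r)$ for $V(y,r)$.

Suppose that $j$ is the largest index in $\{1,\dots,n\}$ with $|x-y|<\lambda r_j$. By the Cauchy--Schwarz inequality, $J(y,x)^2\le C\sum_{k\le j}\lambda^{(j-k)/2}r_k^2/V(r_k)^2$. Thus for every function $u\ge0$,
\begin{equation}\label{eq:hardy}
\frac1N\int J(y,x)^2u(x)\,d\mu(x)\le C\sum_{k=1}^n\frac{r_k^2}{NV(r_k)^2}\sum_{j=k}^n\lambda^{(j-k)/2}\int_{B(y,\lambda r_j)}u\,d\mu .
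\end{equation}

\textbf{Step 1: the case $p\ge2$.} By \eqref{eq:reverse},
\[
\int_{B(y,\lambda r_j)}u\,d\mu\le\M_1u(y)\,V(\tfrac32\lambda r_j)\le6\lambda^{k-j}\,\M_1u(y)\,V(\tfrac32\lambda r_k).
\]
Since $\frac32\lambda\le2-\theta$, property (L1) gives $V(r_k)^2\ge V(\theta r_k)V(\frac32\lambda r_k)$. Insert these bounds in \eqref{eq:hardy}, and use \eqref{eq:active} and Lemma~\ref{lem:sum}. We obtain
\begin{equation}\label{eq:weighted}
\frac1N\int J(y,x)^2u(x)\,d\mu(x)\le C\,\M_1u(y)\sum_{k=1}^n\frac{r_k^2}{NV(\theta r_k)}\le C\,\M_1u(y)H(y)^2 .
\end{equation}
Integrate in $y$, and take the supremum over $u$ in the unit ball of $L^s(\mu)$, where $s\in(1,\infty]$ is conjugate to $p/2$. Lemma~\ref{lem:max} gives $\|D\|_{p/2}\le C\|H\|_p^2$.

Next, \eqref{eq:reverse} gives $NV(r_k)\ge\lambda^{n-k}/6$ for $1\le k\le n$. Hence
\[
\frac{J(y,x)}N\le\Big(\sum_{k=1}^n\frac{r_k^2}{NV(r_k)}\Big)^{1/2}\Big(\sum_{k=1}^n\frac1{NV(r_k)}\Big)^{1/2}\le CH(y).
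\]
Together with \eqref{eq:weighted} for $u=1$, this yields $N^{1-p}\int J(y,x)^p\,d\mu(x)\le CH(y)^p$. Rosenthal's inequality \cite{Ro} states that
\[
\E\Big[\Big(\sum_iZ_i\Big)^{p/2}\Big]\le C\Big(\sum_i\E[Z_i]\Big)^{p/2}+C\sum_i\E[Z_i^{p/2}]
\]
for independent $Z_i\ge0$. So the left side in the lemma is at most
\[
C\int D^{p/2}\,d\mu+CN^{1-p}\iint J^p\,d\mu\,d\mu\le C\|H\|_p^p .
\]

\textbf{Step 2: the case $1<p<2$.} By Jensen's inequality it suffices to bound $\int D^{p/2}d\mu$. Let $w:=\M_2H$. Then $w>0$, and $\|w\|_p\le C\|H\|_p$ by Lemma~\ref{lem:max}. H\"older's inequality gives
\[
\int D^{p/2}\,d\mu\le\Big(\int Dw^{p-2}\,d\mu\Big)^{p/2}\Big(\int w^p\,d\mu\Big)^{1-p/2}.
\]
It is therefore enough to prove that for each $y$,
\begin{equation}\label{eq:goal}
\frac1N\int J(y,x)^2w(x)^{p-2}\,d\mu(x)\le CH(y)^p .
\end{equation}
Let $w_k$ be the infimum of $w$ on $B(y,\lambda r_k)$. For $j\ge k$, \eqref{eq:reverse} shows that the integral of $w^{p-2}$ over $B(y,\lambda r_j)$ is at most $6\lambda^{k-j}w_k^{p-2}V(\lambda r_k)$. By \eqref{eq:hardy}, the left side of \eqref{eq:goal} is at most $C\sum_{k=1}^nt_k$, where
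\[
t_k:=\frac{r_k^2\,V(\lambda r_k)}{NV(r_k)^2}\,w_k^{p-2}.
\]

Fix $k$, and abbreviate
\[
r:=r_k,\quad v_i:=V(i\theta r)\ \ (i=1,2,3),\quad U:=V(r),\quad U':=V((1+3\ep)r),\quad A:=A(y,r).
\]
Let $y'\in B(y,\ep r)$. For $s\le\theta r$ the ball $B(y',s)$ lies in $B(y,3\theta r)$, and $1/N\le v_3<1/2$. Hence $\int_0^{\theta r}s\phi(y',s)\,ds\ge cr^2/(Nv_3)$. Moreover $A(y',r/2)\ge A/4$ by \eqref{eq:move}. These two estimates bound $H(y')$ from below, and the definition of $\M_2$ gives
\[
w_k\ge c\,\frac{v_2}{U'}\Big(\frac{r^2}{Nv_3}+A\Big)^{1/2}.
\]
Since $V(\lambda r)\le U'$, it follows that
\[
t_k\le C\,\frac{r^2}{Nv_2}\Big(\frac{r^2}{Nv_3}+A\Big)^{p/2-1}\Big(\frac{U'}U\Big)^{3-p}\Big(\frac{v_2}U\Big)^{p-1}.
\]

We now apply (L1) twice. First,
\[
\log\frac{U'}U\le\frac{3\ep}{1-\ep}\log\frac U{v_2},\qquad\text{and}\qquad(3-p)\frac{3\ep}{1-\ep}\le7\ep=p-1.
\]
So the product of the last two factors in the bound for $t_k$ is at most $1$. Second, $\tau:=v_2/v_1\ge1$ satisfies $v_3\le\tau^2v_1$. With $G:=r^2/(Nv_1)$ we get
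\[
t_k\le C\,\frac G\tau\Big(\frac G{\tau^2}+A\Big)^{p/2-1}\le C\tau^{1-p}\,G\,(G+A)^{p/2-1}\le C\,g(y,\theta r_k)\,h(y,\theta r_k)^{p-2}.
\]
The last step uses \eqref{eq:active} and \eqref{eq:shift}. Summing over $k$ with Lemma~\ref{lem:sum} proves \eqref{eq:goal}.
\end{proof}

For a signed measure $\sigma$ of total mass zero, let $\|\sigma\|_*$ be the supremum of $\int f\,d\sigma$ over all bounded Lipschitz functions $f$ with $\|\nabla f\|_q\le1$. The next lemma is a version of the linearization bounds in \cite{Pe,Le}.

\begin{lem}\label{lem:lin}
Let $\nu_0,\nu_1\in\Prob(\R^d)$ be absolutely continuous with respect to $\mu$, with $\nu_0,\nu_1\ge\mu/2$. Then $\W_p(\nu_0,\nu_1)\le2\|\nu_1-\nu_0\|_*$.
\end{lem}

\begin{proof}
Let $f$ be bounded and Lipschitz, and put $f_s(x):=\inf_y\{f(y)+|x-y|^p/(ps^{p-1})\}$, with $f_0:=f$. This function is bounded and Lipschitz in $(s,x)$, and $\partial_sf_s=-|\nabla f_s|^q/q$ almost everywhere. Let $\nu_s:=(1-s)\nu_0+s\nu_1\ge\mu/2$. For almost every $s$,
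\[
\frac d{ds}\int f_s\,d\nu_s\le\|\nu_1-\nu_0\|_*\|\nabla f_s\|_q-\frac1{2q}\|\nabla f_s\|_q^q\le\frac{2^{p-1}}p\|\nu_1-\nu_0\|_*^p .
\]
Integrate over $s\in[0,1]$. By Kantorovich duality, the supremum over $f$ of $\int f_1\,d\nu_1-\int f\,d\nu_0$ equals $\T_p(\nu_0,\nu_1)/p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Let $K_y$ be the measure $\mu$ conditioned on the ball $B(y,r_{n(y)}(y))$. Put
\[
\hat\mu_N:=\frac1N\sum_{i=1}^NK_{X_i},\qquad\hat\mu:=\int K_y\,d\mu(y).
\]
By \eqref{eq:last},
\begin{equation}\label{eq:smooth}
\E[\T_p(\mu_N,\hat\mu_N)]+\T_p(\mu,\hat\mu)\le C\|H\|_p^p .
\end{equation}

\textbf{Step 1:} We show that $\E[\|\hat\mu_N-\hat\mu\|_*^p]\le C\|H\|_p^p$. Fix $y$ and a bounded Lipschitz function $f$, and let $m_k$ be the $\mu$-average of $f$ over $B(y,r_k)$. By (L3) and \eqref{eq:borell},
\[
\Big|m_0-\int f\,d\mu\Big|\le2\int\Big|f-\int f\,d\mu\Big|\,d\mu\le CR(y)\int|\nabla f|\,d\mu .
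\]
The restriction of $\mu$ to a ball is log-concave. So for $k\ge1$, (L3) also gives
\[
|m_k-m_{k-1}|\le\frac1{V(y,r_k)}\int_{B(y,\lambda r_k)}|f-m_{k-1}|\,d\mu\le\frac{Cr_k}{V(y,r_k)}\int_{B(y,\lambda r_k)}|\nabla f|\,d\mu .
\]
Adding these bounds, we find
\[
\Big|\int f\,d(K_y-\mu)\Big|\le C\int\big(R(y)+J(y,x)\big)|\nabla f(x)|\,d\mu(x).
\]
By the Hahn--Banach theorem there is a vector field $j_y$ with $|j_y|\le C(R(y)+J(y,\cdot))$ such that $\int f\,d(K_y-\mu)=\int\langle j_y,\nabla f\rangle\,d\mu$ for all such $f$.

For fixed points $y_i$ and signs $\epsilon_i$ we thus have $\|\sum_i\epsilon_i(K_{y_i}-\mu)\|_*\le\|\sum_i\epsilon_ij_{y_i}\|_p$. Symmetrize, condition on the sample, and apply the Khintchine--Kahane inequality at each point $x$. This gives
\[
\E[\|\hat\mu_N-\hat\mu\|_*^p]\le C\,\E\Big[\Big(\frac1{N^2}\sum_iR(X_i)^2\Big)^{p/2}\Big]+C\int\E\Big[\Big(\frac1{N^2}\sum_iJ(X_i,x)^2\Big)^{p/2}\Big]\,d\mu(x).
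\]
The second term is bounded by Lemma~\ref{lem:flux}. The first is at most $CN^{-p/2}\|R\|_s^p$ with $s=\max(p,2)$. Since $R$ is $1$-Lipschitz, \eqref{eq:borell} gives $\|R\|_s\le CR(y)$ for every $y$. By \eqref{eq:HR}, the first term is therefore at most $C\|H\|_p^p$ as well.

\textbf{Step 2:} Put $\nu_0:=\frac12(\hat\mu+\mu)$ and $\nu_1:=\frac12(\hat\mu_N+\mu)$. The cost $\T_p$ is convex, so $\W_p(\hat\mu_N,\nu_1)\le2^{-1/p}\W_p(\hat\mu_N,\mu)$ and $\W_p(\nu_0,\mu)\le\W_p(\hat\mu,\mu)$. The triangle inequality and Lemma~\ref{lem:lin} give
\[
(1-2^{-1/p})\,\W_p(\hat\mu_N,\mu)\le\|\hat\mu_N-\hat\mu\|_*+\W_p(\hat\mu,\mu).
\]
Together with Step 1 and \eqref{eq:smooth}, this proves the theorem.
\end{proof}

\subsection{Proof of Corollary \ref{cor:cov}}\label{sec:cor}
Constants now depend on $d$ and $p$. We may assume that $\sigma_d>0$, and we use the coordinates from the proof of Proposition~\ref{prop:cov}. Let $\bar p:=\max(p,3/2)$. Theorem~\ref{thm:main}(b) and Proposition~\ref{prop:cov} give
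\[
\E[\W_1(\mu,\mu_N)]\le\E[\W_p(\mu,\mu_N)]\le\E[\T_p(\mu,\mu_N)]^{1/p}\le C\|H\|_{\bar p}\le C\bar H
\]
and $\|H\|_p\asymp\bar H$. It remains to show that $\bar H\le C\rho_N$ and $\E[\W_1(\mu,\mu_N)]\ge c\rho_N$.

For $r\le\sigma_1$ we have $1/v(r)=\max_{k}\sigma_1\cdots\sigma_k/r^k$. So the last term $\ell$ in \eqref{eq:rho} solves $Nv(\ell)=1$, and $\sigma_1/N\le\ell\le\sigma_1$. Hence
\[
\bar H^2\le\ell^2+\sum_{k=1}^d\frac{\sigma_1\cdots\sigma_k}N\int_\ell^{\sigma_1}r^{1-k}\,dr\le C\ell^2+\frac{\sigma_1^2}N+\frac{\sigma_1\sigma_2\log N}N\le C\rho_N^2 .
\]

We bound $\E[\W_1(\mu,\mu_N)]$ from below by each term of $\rho_N$ in turn. For $r\le\ell$ we have $V(x,r)\le Cv(r)\le Cr/(N\ell)$. So $N$ balls of radius $c\ell$ carry at most half of the mass, and $\W_1(\mu,\mu_N)\ge c\ell$. Testing with the first coordinate and using the Marcinkiewicz--Zygmund inequality gives $\E[\W_1(\mu,\mu_N)]\ge c\sigma_1/\sqrt N$.

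For the middle term let $d\ge2$ and $M:=\lceil\sigma_1/\sigma_2\rceil$. We may assume that $N$ is large and $M\le\sqrt N$, since otherwise $\sigma_2\log N\le C\sigma_1$. Projecting on the first two coordinates does not increase $\W_1$, so we may also assume that $d=2$. By the lower bound on the density, $\mu\ge(c/M)\sum_{j=1}^Mu_j$. Here the $u_j$ are the uniform laws on $M$ squares of side $s=c\sigma_2$, at mutual distances at least $s$.

Sample from $\mu$ by first choosing a component of this mixture, and let $N_j$ samples come from $u_j$. Given these choices, $\mu_N-\mu$ is the sum of the centered random measure
\[
Z:=\sum_{j=1}^M\frac{N_j}N\big((u_j)_{N_j}-u_j\big)
\]
and an independent random measure. Let $\|\cdot\|$ be the norm dual to the Lipschitz seminorm, and let $Z'$ be a conditionally independent copy of $Z$. Then $\E\|\mu_N-\mu\|\ge\frac12\E\|Z-Z'\|\ge\frac12\E\|Z\|$. If we take on each square a $1$-Lipschitz function vanishing at its center, these functions together form a $2$-Lipschitz function on the union of the squares. Therefore
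\[
\|Z\|\ge\frac12\sum_j\frac{N_j}N\,\W_1\big(u_j,(u_j)_{N_j}\big).
\]
The theorem of Ajtai, Koml\'os and Tusn\'ady \cite{AKT} gives $\E[\W_1(u_j,(u_j)_n)]\ge cs\sqrt{\log n/n}$. Each $N_j$ is binomial with mean $cN/M\ge c\sqrt N$, and we conclude that
\[
\E[\W_1(\mu,\mu_N)]\ge c\,\frac{Ms}N\sqrt{\frac NM\log N}\ge c\sqrt{\frac{\sigma_1\sigma_2\log N}N}.
\]
This completes the proof. \qed

\end{document}
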